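\documentclass[reqno]{amsart}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Introthm}{Theorem}
\renewcommand{\theIntrothm}{\Alph{Introthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\thick}{thick}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Arf}{Arf}
\DeclareMathOperator{\Symp}{Sp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}

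\title[Self-injective special biserial algebras]{Derived equivalence classification of self-injective special biserial algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify self-injective special biserial algebras over an arbitrary field up to derived equivalence, and show that this class is closed under derived equivalence. The symmetric case over an algebraically closed field is the classification of Brauer graph algebras by Opper and Zvonareva. The complete invariant is a surface with a periodic diffeomorphism, multiplicities, a line field and a cohomology class. Over an algebraically closed field we reduce it to an explicit list, which includes a generalized Arf invariant. The proof rests on a description of all tilting complexes. As applications we prove one conjecture of Xing on fractional Brauer graph algebras, disprove and correct another, and classify Brauer graph algebras over every field.
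\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\noindent Self-injective special biserial algebras are tame algebras whose quiver and relations can be drawn on an oriented surface. Over an algebraically closed field the symmetric ones are the Brauer graph algebras \cite{Sch}. The class also contains the self-injective Nakayama algebras, the $r$-fold trivial extensions of gentle algebras, the quantized Brauer graph algebras of \cite{GSS} and the biserial fractional Brauer graph algebras of Li and Liu \cite{LL}.

Building on work of Antipov \cite{An}, Opper and Zvonareva \cite{OZ} classified non-local Brauer graph algebras over an algebraically closed field. Two of them are derived equivalent exactly when their graphs have the same numbers of vertices, edges and faces, have the same multi-sets of multiplicities and of perimeters, and are both bipartite or both not. We call these the \emph{Opper--Zvonareva conditions}. In this paper we remove both the symmetry hypothesis and the hypothesis on the field.

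A connected non-simple self-injective special biserial algebra over a field $k$ is given by a ribbon graph $\Gamma$, a degree for each vertex and a scalar for each edge. The Nakayama permutation acts on the closed surface $\Sigma$ of $\Gamma$ as a diffeomorphism $\nu$ of finite order $r$, and each vertex $v$ has a multiplicity $m_v$ prime to $r$. Let $g$ be the genus of $S=\Sigma/\langle\nu\rangle$, and let $O\subset S$ be the set of branch points which come from midpoints of edges. A loop in $S$ which avoids $O$, the vertices and the centres of the faces has a winding number $\omega$, a monodromy $\phi$ in the cover $\Sigma\to S$, and a scalar $\kappa$. We put $\theta=(\omega,\phi,\kappa)\in\Z\times\Z/r\times k^*$. The values of $\theta$ on $2g$ standard loops define a finitely generated abelian group $U$ and an element $\Arf$ of a quotient of $U\otimes U$, see Definition \ref{DefArf}.

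Call the algebra \emph{exceptional} if its radical has square zero, or if its radical has cube zero and its quiver is an oriented cycle with all arrows doubled. An exceptional algebra is the only basic algebra in its derived equivalence class (Proposition \ref{PropExceptional}). For the others we prove the following.

\begin{Introthm}[Theorem \ref{ThmNumerical}]\label{IntroA}
Let $A$ and $A'$ be connected non-simple self-injective special biserial algebras over an algebraically closed field, with $A$ not exceptional. They are derived equivalent if and only if they have
\begin{enumerate}
\item the same numbers $r$, $g$ and $|O|$;
\item the same multi-set of multiplicities, and the same multi-set of values of $\theta$ on the loops around the faces of $S$;
\item the same group $U$ and the same invariant $\Arf$.
\end{enumerate}
\end{Introthm}

\noindent Beyond the symmetric case, derived equivalence classes were known for representation-finite algebras \cite{As} and for certain domestic ones, see for instance \cite{BHS}. The closest earlier work is that of Xing \cite{X1,X2,X3} on biserial fractional Brauer graph algebras, in which the commutativity relations carry no scalars. For the \emph{admissible} ones, those with $O=\emptyset$, he introduced the monodromy $\phi$ and proved that a diffeomorphism preserving $m$, $\omega$ and $\phi$ yields a derived equivalence \cite[Theorem 1.2]{X3}. He showed that the data in (1) and (2) and bipartiteness are derived invariants, and conjectured that they are complete. He proved this for $g=0$ and for non-bipartite graphs with $g\geq2$ \cite[Proposition 1.3, Conjecture 1.4, Theorem 1.5]{X3}. We show that the conjecture fails in every genus $g\geq1$ (Example \ref{ExCounter}). The missing invariants are a greatest common divisor in genus one and a classical Arf invariant in higher genus (Corollary \ref{CorFractional}).

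The main difficulty in Theorem \ref{IntroA} is the necessity of (3). We obtain it by determining all tilting complexes. A \emph{spine} is a graph in $\Sigma$ with the same vertices and face centres as $\Gamma$. It admits a \emph{grading}, unique up to shift, precisely when its line field is homotopic to that of $\Gamma$.

\begin{Introthm}[Theorems \ref{ThmSpineToTilting} and \ref{ThmAllTilting}]\label{IntroB}
Over any field, the basic tilting complexes over a connected non-simple self-injective special biserial algebra correspond bijectively to the $\nu$-invariant graded spines of its surface. Their endomorphism algebras are self-injective special biserial. In particular, this class of algebras is closed under derived equivalence, up to Morita equivalence.
\end{Introthm}

\noindent Closure was proved for Brauer graph algebras over an algebraically closed field in \cite{AZ}. For biserial fractional Brauer graph algebras it is \cite[Conjecture 1.3]{X2}, which was known in the tilting-discrete case and which we prove in Corollary \ref{CorClosure}. Two-term tilting complexes were described in \cite{AAC,X2}. Theorem \ref{IntroB} leads to the general form of the classification.

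\begin{Introthm}[Theorem \ref{ThmGeometric}]\label{IntroC}
Let $A$ and $A'$ be as in Theorem \ref{IntroA}, but over an arbitrary field. They are derived equivalent if and only if their decorated surfaces (Definition \ref{DefSurface}) are isomorphic.
\end{Introthm}

\noindent Over $\mathbb R$ or $\mathbb Q$ the Opper--Zvonareva conditions are no longer sufficient for Brauer graph algebras. Corollary \ref{CorBGA} gives the one further invariant which is needed.

We do not use $A_\infty$-categories. Instead we write the algebra as $\Lambda/z\Lambda$, where $\Lambda$ is an infinite dimensional gentle algebra and $z$ is a normal non-zero-divisor. We lift tilting complexes first to $\Lambda$ and then to its universal cover, where they become trees of chords in a disc. Lifting of tilting complexes goes back to Rickard \cite{Ri2}. It was applied to ribbon graph orders and their central quotients by Gnedin \cite{Gn1,Gn2} and Eisele \cite{Ei}. To our knowledge, Gnedin, Opper and Zvonareva have also announced a study of Brauer graph algebras through these orders, and we claim no priority for Theorem \ref{IntroB} in that case. Its model is the description of tilting complexes over gentle algebras in \cite{APS,Op}. The passage from Theorem \ref{IntroC} to Theorem \ref{IntroA} needs a classification of mapping class group orbits. It extends those for line fields \cite{Ka,LP} and for finite abelian covers \cite{Ed}.

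\section*{Conventions}
\noindent The field $k$ is arbitrary unless stated otherwise, and all equivalences are $k$-linear. Modules are right modules and paths are composed from right to left. Thus a path from $e$ to $e'$ is a morphism $P_e\to P_{e'}$ of projective modules. We write $\per R$ for the homotopy category of bounded complexes of finitely generated projective $R$-modules. An object $X$ has \emph{no self-extensions} if $\Hom(X,X[j])=0$ for all $j\neq0$. It is \emph{tilting} if moreover $\thick X=\per R$. By \cite{Ri1}, the algebras derived equivalent to $R$ are the endomorphism algebras of its tilting complexes.

\section{Self-injective special biserial algebras and their surfaces}

\noindent In this section we present the algebras by ribbon graphs, attach a surface to each presentation, and show that the presentation is essentially unique.

\subsection{Biserial graphs and their algebras}
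An algebra $kQ/I$ with $I$ admissible is \textbf{special biserial} if at most two arrows start and at most two arrows end at each vertex, and each arrow has non-zero product with at most one arrow on either side.

A \textbf{ribbon graph} $\Gamma$ is a finite non-empty set $H$ of half-edges with a permutation $\rho$ and a fixed point free involution $\iota$ which together act transitively. The orbits of $\rho$, $\iota$ and $\iota\rho$ are the vertices, edges and faces. Their sets are $V$, $E$ and $F$. The size of a vertex $v$ is its valency $\val(v)$, and the size of a face is its perimeter. We write $\bar h$ for the edge of $h$, and we also regard $h$ as this edge oriented from $h$ to $\iota h$.

The quiver $Q$ has vertex set $E$ and arrows $a_h\colon\bar h\to\ov{\rho h}$ for $h\in H$. The \textbf{ribbon graph order} is
\[\Lambda=\Lambda(\Gamma)=kQ/(a_{\iota\rho h}a_h\mid h\in H).\]
It has a basis consisting of the idempotents $e\in E$ and the paths $a_h^{(i)}=a_{\rho^{i-1}h}\cdots a_{\rho h}a_h$ with $i\geq1$.

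\begin{definition}
A \textbf{biserial graph} is a triple $\bG=(\Gamma,d,q)$. Here $\Gamma$ is a ribbon graph, and $d\colon V\to\Z_{>0}$ is a function, also viewed as a function on $H$, such that the permutation $\nu(h)=\rho^{d(h)}h$ commutes with $\iota$. The function $q\colon H\to k^*$ satisfies $q(\iota h)=q(h)^{-1}$. With $C_h=a_h^{(d(h))}$ we put
\[A(\bG)=\Lambda/\big(q(h)C_h+C_{\iota h}\mid h\in H\big).\]
\end{definition}

\noindent For $q\equiv-1$ these are the \textbf{biserial fractional Brauer graph algebras}. If also $\nu=\mathrm{id}$, they are the \textbf{Brauer graph algebras}.

Choose $c_h\in k^*$ with $q(h)=c_h/c_{\iota h}$. Define $z\in\Lambda$ and an automorphism $\psi$ of $\Lambda$ by
\[z=\sum_{h\in H}c_hC_h,\qquad \psi(e)=\nu e,\qquad\psi(a_h)=\frac{c_{\rho h}}{c_h}\,a_{\nu h}.\]
One checks on the basis that $z$ is a non-zero-divisor, that $zx=\psi(x)z$ for all $x$, and that $\psi(z)=z$. Hence $A=A(\bG)$ equals $\Lambda/z\Lambda$, and $\psi$ acts on $A$. A basis of $A$ consists of the idempotents, the paths $a_h^{(i)}$ with $0<i<d(h)$, and one $C_h$ for each edge. A linear form which is non-zero on the $C_h$ and zero on the other basis elements is non-degenerate. So $A$ is self-injective, and the $C_h$ span its socle. After the redundant arrows with $d(h)=1$ are deleted, the presentation is special biserial.

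The converse is essentially known, compare \cite{LL}. We include a proof which keeps track of the scalars.

\begin{prp}\label{PropStructure}
Every connected non-simple self-injective special biserial algebra $A$ is isomorphic to some $A(\bG)$.
\end{prp}
\begin{proof}
The left and right socles of $A$ agree. The socle elements starting at a vertex $e$ of the quiver form a line, and they end at $\pi e$ for a permutation $\pi$. Each arrow $a$ is the first arrow of a unique non-zero path $C_a$ in the socle, and the last arrow of a unique such path. So as many arrows start at $e$ as end at $\pi e$, namely one or two. If there is one, add an arrow $a\colon e\to\pi e$ representing a non-zero socle element, and put $C_a=a$. Now two arrows start and two arrows end at each vertex.

Let $H$ be the set of arrows and let $\iota$ exchange arrows with the same source. For $a$ outside the socle let $\rho a$ be the arrow with $\rho(a)a\neq0$. This permutes the arrows outside the socle. Extend it to a permutation of $H$ such that $\rho a$ always starts where $a$ ends. Let $d(a)$ be the length of $C_a$. Deleting the first arrow of $C_a$ gives a path outside the socle. Hence $d(\rho a)\geq d(a)$, and $d$ is constant on $\rho$-orbits. The permutation $\nu$ sends the arrows starting at $e$ to those starting at $\pi e$, so it commutes with $\iota$. Define $q$ by $q(a)C_a+C_{\iota a}=0$. We obtain a surjection $A(\bG)\to A$ which kills no $C_h$. It is therefore injective.
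\end{proof}

\subsection{The surface of a biserial graph}
The permutation $\nu$ commutes with $\rho$ and $\iota$, so $\langle\nu\rangle$ acts freely on $H$. Let $r$ be its order. Then $r=\val(v)/\gcd(\val(v),d(v))$ for each vertex $v$, and the \textbf{multiplicity}
\[m_v=r\,d(v)/\val(v)\]
is an integer prime to $r$.

Embed $\Gamma$ in a closed oriented surface $\Sigma$, so that $\rho$ is the counter-clockwise order and the faces are discs. Identify $F$ with a set of centres of these discs, and put $\Sigma^\circ=\Sigma\setminus(V\cup F)$. Cut each face into triangles with apex at its centre, and make them ideal hyperbolic triangles glued without shear. This gives a complete hyperbolic metric on $\Sigma^\circ$ for which $\nu$ is an isometry. The map $\nu$ fixes each vertex $v$ and rotates around it by $2\pi m_v/r$.

Up to homotopy there is a unique line field $\eta=\eta_\Gamma$ on $\Sigma^\circ$ which is tangent to small circles around the vertices and transverse to the edges. This is the line field used in \cite{OZ}. We choose it $\nu$-invariant. Let $\gamma$ be an immersed loop, or an immersed arc which leaves and enters $V$ radially. Its \textbf{winding number} $\omega_\eta(\gamma)$ is the total rotation of $\dot\gamma$ relative to $\eta$, divided by $\pi$. If $\gamma$ follows edges of $\Gamma$ and passes from each to the next along a small circle, then
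\begin{equation}\label{EqWinding}
\omega_\eta(\gamma)=\#\{\text{clockwise passages}\}-\#\{\text{counter-clockwise passages}\}.
\end{equation}
For two line fields the difference $\omega_\eta-\omega_{\eta'}$ is a class in $H^1(\Sigma^\circ,\Z)$, which vanishes if and only if they are homotopic \cite[\S1]{LP}.

The edges form a basis of $H_1(\Sigma\setminus F,V)$, so $q$ is a class in $H^1(\Sigma\setminus F,V;k^*)$. To describe how it changes when arrows are rescaled, replace each vertex $v$ by its circle of directions. For a point $x$ on this circle let $t_x$ be the counter-clockwise path from $x$ to $\nu x$ through the angle $2\pi m_v/r$. Define
\[\var\colon H_1(\Sigma\setminus F,V)\longrightarrow H_1(\Sigma^\circ),\qquad \var(\gamma)=t_x+\nu\gamma-t_y-\gamma\]
for a path $\gamma$ from $x$ to $y$. This map depends only on $(\Sigma,V,F,\nu,m)$. The surface $\Sigma^\circ$ retracts onto the quiver $Q$, and in these terms
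\begin{equation}\label{EqVar}\var(h)=C_h-C_{\iota h}.\end{equation}
So rescaling the arrows multiplies $q$ by an element of $\var^*H^1(\Sigma^\circ;k^*)$, and every element occurs. We write $[q]$ for the coset of $q$ modulo this subgroup.

\begin{definition}\label{DefSurface}
The \textbf{decorated surface} of $\bG$ is $(\Sigma,V,F,\nu,m,\eta,[q])$. An \textbf{isomorphism} of decorated surfaces is an orientation-preserving diffeomorphism $f\colon(\Sigma,V,F)\to(\Sigma',V',F')$ with
\[f\nu=\nu'f,\qquad m'\circ f=m,\qquad f^*\eta'\simeq\eta,\qquad f^*[q']=[q].\]
\end{definition}

\subsection{Uniqueness of the biserial graph}
We call $\bG$ \textbf{exceptional} if $\rho\iota=\iota\rho$ and $d$ is constant with value $1$ or $2$. This is equivalent to $A(\bG)$ being exceptional in the sense of the introduction. For Brauer graph algebras the uniqueness of $\Gamma$ is \cite[Lemma 3.1]{AZ}.

\begin{prp}\label{PropUnique}
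If $\bG$ is not exceptional and $A(\bG')\cong A(\bG)$, then some isomorphism $\Gamma\to\Gamma'$ preserves $d$ and $[q]$. In particular, the decorated surfaces are isomorphic.
\end{prp}
\begin{proof}
Since $\nu\iota=\iota\nu$, the two sets
\[\{h\mid d(h)=d(\iota h)=1\}\quad\text{and}\quad\{h\mid d(h)=d(\iota h)=2,\ \rho\iota h=\iota\rho h\}\]
are stable under $\rho$ and $\iota$. So both are empty. Hence the arrows $a_h$ with $d(h)\geq2$, which we call \emph{proper}, form a basis of $J/J^2$, where $J$ is the radical. Moreover, no two arrows with $d=2$ are parallel. As $J^2\neq0$, the first set is also empty for $\bG'$.

After an inner automorphism we may assume that the isomorphism identifies the idempotents. Let $b_x\in A(\bG)$ be the image of the arrow of $x\in H'$, and let $L(x,h)$ be the coefficient of the proper arrow $a_h$ in $b_x$. Restricted to proper arrows, $L$ is invertible and block diagonal with one block for each edge. So there is a bijection $\beta\colon H\to H'$ which commutes with $\iota$ and satisfies $L(\beta h,h)\neq0$ whenever $d(h)\geq2$.

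Let $d(h)\geq3$. The coefficient of $a_{\rho h}a_h$ in $b_{\iota\rho\beta h}b_{\beta h}=0$ is $L(\iota\rho\beta h,\rho h)L(\beta h,h)$. Hence the column of $\rho h$ has its only non-zero entry in the row $\rho\beta h$. It follows that
\begin{equation}\label{EqBeta}
\beta\rho h=\rho\beta h\quad\text{and}\quad L(\beta\iota h,h)=0\qquad\text{whenever }d(h)\geq3.
\end{equation}
For such $h$ and $i=d(h)-1$, the product $b_{\rho^{i-1}\beta h}\cdots b_{\beta h}$ involves $a_h^{(i)}$, so it is not in the socle. Thus $d'(\beta h)\geq d(h)$. This inequality is clear when $d(h)\leq2$. Comparing dimensions gives $d'\circ\beta=d$.

Grade both algebras by giving $a_h$ the degree $1/d(h)$. We claim that for $d(h)\geq2$,
\[b_{\beta h}=L(\beta h,h)\,a_h+\text{terms of higher degree}.\]
Put $y=\iota h$. Only the terms $a_y^{(i)}$ with $0<i<d(y)$ need attention. If $d(y)\leq d(h)$, such a term has higher degree unless $i=1$ and $d(y)=d(h)$. In that case it does not occur, by \eqref{EqBeta} or because $a_y$ and $a_h$ are not parallel. If $d(y)>d(h)$, then $d(y)\geq3$, and $y$ and $h$ belong to different vertices. Take $i$ minimal such that $a_y^{(i)}$ occurs in $b_{\beta h}$. If $i+1<d(y)$, then $a_y^{(i)}a_{\rho^{-1}y}$ has a non-zero coefficient in $b_{\beta h}b_{\beta\rho^{-1}y}$. But this product is zero by \eqref{EqBeta}. So $i=d(y)-1$, and the degree of the term is at least $2/3>1/d(h)$. This proves the claim.

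The isomorphism therefore respects the filtrations by degree. The associated graded map sends the proper arrow of $\beta h$ to a non-zero multiple of $a_h$, so it is again an isomorphism. Since $a_{\rho h}a_h\neq0$ for $d(h)\geq 2$, we get $\beta\rho h=\rho\beta h$ for these $h$. For $d(h)=1$ the same follows from $\rho h=\iota\nu\iota h$, and the arrow of $\beta h$ goes to a multiple of $a_h$ because both lie in the socle. So the two presentations differ by $\beta$ and a rescaling of arrows.
\end{proof}

\section{String complexes over ribbon graph orders}

\noindent We describe those tilting complexes over $\Lambda$ which are sums of string complexes. The degrees $d$ and the scalars $q$ play no role here.

\subsection{The universal cover}
The universal cover of $\Sigma^\circ$ is the hyperbolic disc. Let $G$ be its deck group and let $\wt V$ be the set of points on the boundary circle which lie over $V$. A \textbf{chord} $xy$ is the geodesic between two distinct points of $\wt V$, and an \textbf{arc} is the image of a chord in $\Sigma$. The lifts of the edges of $\Gamma$ form a tree $\wt\Gamma$ with vertex set $\wt V$. The chords at a point $x\in\wt V$ are linearly ordered counter-clockwise.

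The order $\Lambda$ is the orbit category, under the free action of $G$, of the following category $\wt\Lambda$. Its objects are the edges of $\wt\Gamma$. Apart from the identities, it has one basis morphism $e\to e'$ whenever $e<e'$ at a common vertex. Two such morphisms compose to a basis morphism if they are at the same vertex, and to zero otherwise.

Let $e_1,\dots,e_n$ be the path from $x$ to $y$ in $\wt\Gamma$. The \textbf{string complex} $\wt X_{xy}$ has the terms $P_{e_1},\dots,P_{e_n}$, and its differential consists of the basis morphisms between consecutive edges. It is defined up to shift. We call $P_{e_1}$ and $P_{e_n}$ its \textbf{end terms} at $x$ and $y$. Its push-down to $\Lambda$ is the string complex $X_\gamma$ of the corresponding arc $\gamma$. For push-downs $X,Y$ of $\wt X,\wt Y\in\per\wt\Lambda$ we have
\begin{equation}\label{EqCover}
\Hom(X,Y)=\bigoplus_{s\in G}\Hom(\wt X,s\wt Y).
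\end{equation}

A finite subtree of $\wt\Gamma$ spans a full subcategory of $\wt\Lambda$. It is a gentle algebra of derived type $\mathbb A$, whose surface is a disc with the vertices of the subtree on its boundary. The description of morphisms and cones in \cite[\S\S3--4]{OPS}, see also \cite{HKK}, therefore gives the following statements. They are insensitive to field extensions.

\begin{lem}\label{LemDisc}
Write $\Hom^*(X,Y)=\bigoplus_j\Hom(X,Y[j])$.
\begin{enumerate}
\item $\Hom^*(\wt X_{xy},\wt X_{xy})=k$.
\item For two chords with no crossing and no common end point, $\Hom^*$ vanishes.
\item If the chords of $\wt X$ and $\wt Y$ cross, then $\Hom(\wt X,\wt Y[j])\neq0\neq\Hom(\wt Y,\wt X[1-j])$ for some $j$.
\item If $xy<xw$ at $x$, then $\Hom^*(\wt X_{xw},\wt X_{xy})=0$ and $\Hom^*(\wt X_{xy},\wt X_{xw})$ is one-dimensional. The cone of a generator is a shift of $\wt X_{yw}$.
\end{enumerate}
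\end{lem}

\noindent For $x\in\wt V$ define a functor $\Phi_x$ from $\wt\Lambda$ to vector spaces. It sends the edges at $x$ to $k$, the basis morphisms at $x$ to the identity, and all other edges and basis morphisms to zero. Then $\Phi_x\wt X_{xy}$ is $k$, placed in the degree of the end term at $x$, and $\Phi_x\wt X_{yw}$ is acyclic for $y,w\neq x$. So $\Phi_x$ sends the generator in (4) to an isomorphism. In particular, this generator has degree zero if and only if the two end terms at $x$ lie in the same degree. In that case we \textbf{normalize} it by requiring that $\Phi_x$ sends it to $1$.

\subsection{Graded spines}
\begin{definition}
A \textbf{spine} is a graph $\Gamma'$ embedded in $\Sigma\setminus F$, with vertex set $V$, such that each component of $\Sigma\setminus\Gamma'$ is a disc containing exactly one point of $F$. We consider spines up to isotopy and represent their edges by arcs. A \textbf{grading} is a choice of shift of $X_\gamma$ for every edge $\gamma$ such that, at each vertex, all end terms lie in the same degree. We then put $X_{\Gamma'}=\bigoplus_\gamma X_\gamma$.
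\end{definition}

\noindent A finite set of arcs is a spine if and only if its lifts do not cross and form a spanning tree $\wt\Gamma'$ of $\wt V$. Indeed, for non-crossing arcs consider a neighbourhood of the arcs and of $V$, with $V$ removed. Both conditions say that its inclusion into $\Sigma^\circ$ is a homotopy equivalence.

\begin{lem}\label{LemGradable}
A spine $\Gamma'$ admits a grading if and only if $\eta_{\Gamma'}\simeq\eta_\Gamma$. The grading is then unique up to a common shift.
\end{lem}
\begin{proof}
Let $\gamma$ be an oriented arc. It is regularly homotopic to the smoothing of its walk in $\Gamma$, since both lift to embedded paths in the disc. A counter-clockwise passage raises the degree in $X_\gamma$ by one, and a clockwise passage lowers it by one. By \eqref{EqWinding}, $\omega_\eta(\gamma)$ is the degree of the first term of $X_\gamma$ minus that of the last. So a grading amounts to a primitive of the cochain $\gamma\mapsto\omega_\eta(\gamma)$ on the connected graph $\Gamma'$.

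The two line fields agree near $V$, and the edges of $\Gamma'$ have winding number zero for $\eta_{\Gamma'}$. On a loop made of edges $\gamma_1,\dots,\gamma_n$ of $\Gamma'$ and pieces of small circles, the two winding numbers therefore differ by $\sum_i\omega_\eta(\gamma_i)$. Such loops generate $H_1(\Sigma^\circ)$. Hence the line fields are homotopic exactly when the cochain has a primitive.
\end{proof}

\noindent We need two facts from \cite[Theorems 2.18 and 2.27]{AI} on silting subcategories. These are the subcategories, closed under sums and summands, which generate a triangulated category and have no self-extensions in positive degrees. First, there are no proper inclusions between them. Second, in a Krull--Schmidt category the indecomposable objects of a silting subcategory form a basis of the Grothendieck group.

\begin{prp}\label{PropOrder}
\begin{enumerate}
\item For a graded spine $\Gamma'$, the complex $X_{\Gamma'}$ is tilting, and the normalized morphisms define an isomorphism $\Lambda(\Gamma')\cong\End(X_{\Gamma'})$.
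\item If a finite sum $X$ of string complexes is tilting, then its distinct summands form a graded spine.
\end{enumerate}
\end{prp}
\begin{proof}
(1) By Lemma \ref{LemDisc}, the morphisms between the string complexes of the edges of $\wt\Gamma'$ are spanned by identities and normalized morphisms, all of degree zero. Applying $\Phi_x$ shows that normalized morphisms at $x$ compose to normalized morphisms. A composite of normalized morphisms at different vertices is zero, because its source and target are disjoint edges of the tree. So these objects form a category which is $G$-equivariantly isomorphic to $\wt\Lambda(\Gamma')$. Now \eqref{EqCover} computes $\Hom^*(X_{\Gamma'},X_{\Gamma'})$. Since $\wt\Gamma'$ is connected, repeated use of Lemma \ref{LemDisc}(4) builds every $\wt X_{xy}$, and in particular every indecomposable projective, from these objects.

(2) Consider all lifts of the summands of $X$. By \eqref{EqCover} there are no morphisms of non-zero degree between them. So their chords do not cross, each chord occurs with only one shift, and end terms at a common vertex lie in the same degree.

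The pull-back of $X$ to $\wt\Lambda$ is a direct sum of these lifts. As $\Lambda\in\thick X$, each $P_e$ lies in the localizing subcategory which they generate in the derived category of $\wt\Lambda$. All these objects are compact, so $P_e$ lies in the thick subcategory which they generate \cite[Lemma 2.2]{Ne}. Hence the lifts are the indecomposable objects of a silting subcategory of $\per\wt\Lambda$, and they form a basis of $K_0(\per\wt\Lambda)$.

Modulo $2$ this group is the space of $1$-chains of the tree $\wt\Gamma$. The boundary map identifies it with the space of reduced $0$-chains on $\wt V$, and sends $[\wt X_{xy}]$ to $x+y$. A set of vectors $x+y$ is a basis exactly when the chords $xy$ form a spanning tree.
\end{proof}

\section{Tilting complexes and invariant spines}

\noindent We now prove Theorems \ref{IntroB} and \ref{IntroC}. Fix $A=A(\bG)=\Lambda/z\Lambda$ and write $\ov X=X\otimes_\Lambda A$. We regard $\psi$ as an automorphism of the categories of projective modules over $\Lambda$ and over $A$. Then $z$ is a natural transformation $\mathrm{id}\to\psi$. For $X\in\per\Lambda$ it gives an exact sequence of complexes and isomorphisms
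\begin{equation}\label{EqSES}
0\to\psi^{-1}X\xrightarrow{\ z\ }X\to\ov X\to0,\qquad Xz^n/Xz^{n+1}\cong\psi^{-n}\ov X.
\end{equation}

\subsection{The tilting complex of a spine}
Let $\Gamma'$ be a $\nu$-invariant graded spine. Put $d'(v)=m_v\val_{\Gamma'}(v)/r$, and let $q'$ be given by the values of the cohomology class $q$ on the oriented edges of $\Gamma'$.

For $x\in\wt V$ over $v$, let $\nu_x$ be the lift of $\nu$ which fixes $x$ and moves the edges of $\wt\Gamma$ at $x$ forward by $d(v)$ steps. It is a parabolic isometry, so it fixes no other point of $\wt V$. Its $r$-th power is the $m_v$-th power of the generator of the stabilizer of $x$ in $G$. Hence $\nu_x$ moves the edges of $\wt\Gamma'$ at $x$ forward by $d'(v)$ steps. It follows that $\bG'=(\Gamma',d',q')$ is a biserial graph with the same $\nu$ and $m$. By Lemma \ref{LemGradable}, its decorated surface is isomorphic to that of $\bG$.

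\begin{thm}\label{ThmSpineToTilting}
The complex $T_{\Gamma'}=\ov{X_{\Gamma'}}$ is a tilting complex over $A$, and $\End(T_{\Gamma'})\cong A(\bG')$.
\end{thm}
\begin{proof}
Let $\gamma$ be an edge of $\Gamma'$, oriented by its half-edge $h'$. Lift it to a chord $x_0x_n$, and let $x_0,x_1,\dots,x_n$ be the vertices of the corresponding path in $\wt\Gamma$. Let $h_1,\dots,h_n\in H$ be the images of the oriented edges of this path. The automorphism $\psi$ sends the path $a_h^{(i)}$ to $c_{\rho^ih}c_h^{-1}a_{\nu h}^{(i)}$. So scalars $u_1,\dots,u_n\in k^*$ with
\begin{equation}\label{EqU}u_ic_{\iota h_i}=u_{i+1}c_{h_{i+1}}\qquad(0<i<n)\end{equation}
define an isomorphism $u\colon\psi X_\gamma\to X_{\nu\gamma}$. This holds for any arc $\gamma$.

The $i$-th component of $uz\colon X_\gamma\to X_{\nu\gamma}$ is $u_i(c_{h_i}C_{h_i}+c_{\iota h_i}C_{\iota h_i})$. Write $uz=\zeta_0+\dots+\zeta_n$, where $\zeta_j$ consists of the term $C_{\iota h_j}$ of the $j$-th component and the term $C_{h_{j+1}}$ of the next one, as far as they exist. Basis morphisms at different vertices compose to zero. Together with \eqref{EqU}, this shows that $\zeta_j$ is the push-down of a chain map
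\[\wt X_{x_0x_n}\longrightarrow\nu_{x_j}\wt X_{x_0x_n}.\]

Let $0<j<n$. Then $\nu_{x_j}$ fixes neither $x_0$ nor $x_n$. It is an automorphism of the tree $\wt\Gamma'$ which preserves the distance to $x_j$, so it maps no vertex of this tree to a neighbour. Thus the chord $x_0x_n$ and its image have no common end point. They do not cross either, so $\zeta_j$ is null-homotopic by Lemma \ref{LemDisc}(2).

Applying $\Phi_{x_0}$ and $\Phi_{x_n}$ gives $\zeta_0=u_1c_{h_1}C_{h'}$ and $\zeta_n=u_nc_{\iota h_n}C_{\iota h'}$ in $\Lambda'=\Lambda(\Gamma')$. By \eqref{EqU}, the ratio of these two coefficients is $\prod_iq(h_i)=q'(h')$.

Put $X=X_{\Gamma'}$. Summing over all edges gives an isomorphism $u\colon\psi X\to X$ such that $z'=uz\in\Lambda'$ is a non-zero-divisor with $\Lambda'/z'\Lambda'=A(\bG')$. By \eqref{EqSES} the sequence $0\to X\xrightarrow{z'}X\to\ov X\to0$ is exact. Apply $\Hom_\Lambda(X,-)$, and use Proposition \ref{PropOrder}(1) and $\Hom_\Lambda(X,\ov X[j])=\Hom_A(\ov X,\ov X[j])$. We find that $\ov X$ has no self-extensions and that reduction induces $\Lambda'/z'\Lambda'\cong\End(\ov X)$. Finally, $\Lambda\in\thick X$ implies $A\in\thick\ov X$.
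\end{proof}

\subsection{Lifting tilting complexes}
Let $D$ be a positive common multiple of the numbers $d(v)$, and give $a_h$ the \textbf{weight} $D/d(h)$. This grades $\Lambda$ and $A$, and $z$ has weight $D$. A complex is \textbf{weighted} if its terms are graded modules and its differential preserves weights. Every string complex can be weighted.

\begin{lem}\label{LemFiltration}
Let $X\in\per\Lambda$ be weighted. If $\ov X$ has no self-extensions and $\add\psi\ov X=\add\ov X$, then $X$ has no self-extensions.
\end{lem}
\begin{proof}
The complex $\Hom^\bullet(X,X)$ is the direct sum of its weight components. Its filtration by the subcomplexes $\Hom^\bullet(X,Xz^n)$ is finite on each component. By \eqref{EqSES} the subquotients are the complexes $\Hom_A^\bullet(\ov X,\psi^{-n}\ov X)$, and their cohomology lies in degree zero.
\end{proof}

\noindent We recall a standard rigidity argument, see \cite{HS,Ro}. Let $k$ be algebraically closed and let $T$ be a perfect complex over a finite dimensional algebra. The group $\mathcal G=\prod_i\operatorname{Aut}(T^i)$ acts on the variety of differentials on the modules $T^i$. Tangent vectors at $T$ are chain maps $T\to T[1]$, and the null-homotopic ones are tangent to the orbit. So the orbit of $T$ is open if $\Hom(T,T[1])=0$. Suppose in addition that $k^*$ acts algebraically on the algebra and fixes a complete set of primitive idempotents. Then the elements of $k^*$ which preserve this orbit form an open subgroup, so all elements preserve it.

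\begin{lem}\label{LemStable}
Let $k$ be algebraically closed and let $T$ be a tilting complex over $A$. Then $T$ can be weighted for a suitable $D$, and $\add\psi T=\add T$.
\end{lem}
\begin{proof}
Let $k^*$ act on $A$ through the weights. By rigidity, the stabilizer of the differential of $T$ in $\mathcal G\rtimes k^*$ maps onto $k^*$. So it has a cocharacter which maps to $t\mapsto t^n$ for some $n\geq1$. After replacing $D$ by $nD$, the eigenspaces of this cocharacter make $T$ weighted.

Let $\mathcal A$ be the category of indecomposable graded projective $A$-modules. It has the same presentation as $A$, with $H$ replaced by $H\times\Z$ and
\[\iota(h,i)=(\iota h,i),\qquad\rho(h,i)=\big(\rho h,\,i+D/d(h)\big),\qquad\nu(h,i)=(\nu h,\,i+D).\]
Here no power of $\nu$ reverses an edge. So there is a function $s\colon H\times\Z\to\{0,1\}$ with $s(\nu x)=s(x)=1-s(\iota x)$. The rescaling $\sigma_t(a_x)=t^{s(\rho x)-s(x)}a_x$ fixes every $C_x$, and hence defines an action of $k^*$ on $\mathcal A$. Rigidity, applied to a finite full subcategory containing the terms of $T$, gives $\sigma_{-1}T\cong T$.

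The formula $\operatorname{tr}(c_xC_x)=(-1)^{s(x)}$ is compatible with the relations. It defines perfect pairings $\mathcal A(P',\psi P)\times\mathcal A(P,P')\to k$. We have
\[\operatorname{tr}(p\,a_x)=\operatorname{tr}\big(\psi\sigma_{-1}(a_x)\,p\big)\]
for every path $p$ from $\ov{\rho x}$ to $\ov{\nu x}$. Indeed, both sides equal $(-1)^{s(x)}/c_x$ if $pa_x$ is the path $C_x$, and both vanish otherwise. So $\psi\sigma_{-1}$ is the Serre functor of $\mathcal A$, that is, the graded Nakayama functor. Hence $\psi T$ is isomorphic to the image of $T$ under the Nakayama functor. Over a self-injective algebra over an algebraically closed field, this functor fixes every basic tilting complex up to isomorphism \cite[Theorem A.4]{Ai}, \cite{AR}. The claim follows.
\end{proof}

\begin{thm}\label{ThmAllTilting}
The map $\Gamma'\mapsto T_{\Gamma'}$ is a bijection from the $\nu$-invariant graded spines to the isomorphism classes of basic tilting complexes over $A$.
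\end{thm}
\begin{proof}
Let $T$ be a basic tilting complex. In Steps 1--3 we assume that $k$ is algebraically closed, and we weight $T$ by Lemma \ref{LemStable}.

\smallskip\noindent\textbf{Step 1: $T$ lifts to $\Lambda$.} Lift the terms of $T$ to graded projective $\Lambda$-modules $X^i$, and lift its differential to maps $\partial$ which preserve weights. Suppose that $\partial^2\equiv0$ modulo $z^n$, where $n\geq1$. Then $\partial^2$ induces a chain map $T\to\psi^{-n}T[2]$. It is null-homotopic by Lemma \ref{LemStable}, and the homotopy can be chosen homogeneous. Subtracting a lift of this homotopy from $\partial$ gives $\partial^2\equiv0$ modulo $z^{n+1}$. For large $n$ no non-zero map $X^i\to X^{i+2}z^n$ preserves weights. So we reach a weighted complex $X$ with $\ov X=T$. By Lemma \ref{LemFiltration} it has no self-extensions.

\smallskip\noindent\textbf{Step 2: $X$ is a sum of string complexes.} The indecomposable graded projective $\Lambda$-modules generated in a fixed finite interval of weights form a finite dimensional gentle algebra. For a large interval, $X$ is a perfect complex over this algebra without self-extensions. By \cite{BM}, each of its indecomposable summands is a string complex or a band complex. A band complex lies in a family over $k^*$ of minimal complexes with the same terms, in which each isomorphism class occurs finitely often. Its orbit is therefore not open, so it has a self-extension. Thus only string complexes occur. Forgetting the weights turns them into complexes $X_\gamma$.

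Recall that $\psi X_\gamma\cong X_{\nu\gamma}$, and replace $X$ by $\bigoplus_{i=0}^{r-1}\psi^iX$. Now the set of arcs of $X$ is $\nu$-invariant, $\psi X\cong X$ and $\add\ov X=\add T$. By Lemma \ref{LemFiltration}, $X$ still has no self-extensions.

\smallskip\noindent\textbf{Step 3: $X$ generates.} The order $\Lambda$ is finite over the central subalgebra generated by $\sum_v\sum_{h\in v}a_h^{(\val v)}$. So $\Hom(X,Y)$ is a finitely generated $\End(X)$-module for all $Y\in\per\Lambda$.

Put $Y_0=\Lambda$ and choose $j_0$ with $\Hom(X,Y_0[j])=0$ for $j>j_0$. Given a weighted complex $Y_n$, finitely many homogeneous generators of $\Hom(X,Y_n[j_0-n])$ define a map from a sum of copies of $X[n-j_0]$ to $Y_n$. Its cone $Y_{n+1}$ is again weighted. By induction,
\[\Hom(X,Y_n[j])=0\qquad\text{for }j>j_0-n.\]
By \eqref{EqSES} and $\psi X\cong X$, the same holds for $\Hom(\ov X,\ov{Y_n}[j])$. Since $A\in\thick\ov X$, the complex $\ov{Y_n}$ has no cohomology in degrees $\geq0$ once $n$ is large. The graded Nakayama lemma, applied to the highest cohomology of $Y_n$, shows the same for $Y_n$. So the map $\Lambda\to Y_n$ vanishes. Hence $\Lambda$ is a summand of its fibre, which lies in $\thick X$.

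By Proposition \ref{PropOrder}(2), the summands of $X$ form a $\nu$-invariant graded spine $\Gamma'$. Thus $\add T=\add T_{\Gamma'}$. Both complexes are basic, so they are isomorphic.

\smallskip\noindent\textbf{Step 4: arbitrary fields.} By the above there is a $\nu$-invariant graded spine $\Gamma'$ such that $T$ and $T_{\Gamma'}$ have the same additive closure over the algebraic closure of $k$. Then $T\oplus T_{\Gamma'}$ has no self-extensions over $k$. There are no proper inclusions of silting subcategories, so $T\cong T_{\Gamma'}$.

\smallskip\noindent\textbf{Step 5: injectivity.} If $T_{\Gamma'}\cong T_{\Gamma''}$, then $X_{\Gamma'}\oplus X_{\Gamma''}$ is tilting by Lemma \ref{LemFiltration}. By Proposition \ref{PropOrder}(2), one graded spine contains both $\Gamma'$ and $\Gamma''$. So they are equal.
\end{proof}

\subsection{Classification by decorated surfaces}

\begin{thm}\label{ThmGeometric}
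If the decorated surfaces of $\bG$ and $\bG'$ are isomorphic, then $A(\bG)$ and $A(\bG')$ are derived equivalent. The converse holds if $\bG$ is not exceptional.
\end{thm}
\begin{proof}
Let $f$ be an isomorphism. Then $f^{-1}(\Gamma')$ is a $\nu$-invariant spine, and it admits a grading by Lemma \ref{LemGradable}. By Theorem \ref{ThmSpineToTilting}, its tilting complex has the endomorphism algebra $A(\Gamma',d',f_*q)$. Since $[f_*q]=[q']$, a rescaling of arrows identifies this algebra with $A(\bG')$.

Conversely, suppose that the algebras are derived equivalent. By Theorems \ref{ThmAllTilting} and \ref{ThmSpineToTilting}, $A(\bG)\cong A(\bG'')$ for some $\bG''$ with the same decorated surface as $\bG'$. Now apply Proposition \ref{PropUnique}.
\end{proof}

\begin{prp}\label{PropExceptional}
If $\bG$ is exceptional, then every basic algebra derived equivalent to $A(\bG)$ is isomorphic to $A(\bG)$.
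\end{prp}
\begin{proof}
Such an algebra is $A(\bG')$ for an invariant graded spine $\Gamma'$, which has as many vertices and edges as $\Gamma$. A ribbon graph with $\rho\iota=\iota\rho$ has one vertex or two vertices of equal valency, and it is determined by its numbers of vertices and edges.

If $d\equiv1$, all valencies of $\Gamma$ equal $r$. Those of $\Gamma'$ are positive multiples of $r$, so they equal $r$ too, and $d'\equiv1$. Both algebras are then the cyclic Nakayama algebra with $|E|$ simple modules and radical square zero.

If $d\equiv2$, then $(\iota\rho)^2=\nu$. That is, $\nu$ rotates each face by two steps. Perimeters are winding numbers by \eqref{EqWinding}, so each face has the same perimeter in $\Gamma'$. Hence $\iota\rho\iota=\nu\rho^{-1}$ also holds in $\Gamma'$. This shows that $\iota$ permutes the vertices of $\Gamma'$, so they have equal valency. Therefore $d'\equiv2$, the maps $\rho$ and $\iota$ commute in $\Gamma'$, and $\Gamma'\cong\Gamma$.

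The class $[q]$ lies in $K\otimes k^*$, where $K$ is the cokernel of $\var^*$ on integral cohomology. By \eqref{EqVar}, $K$ has generators $x_h$ and relations $x_{\iota h}=x_{\rho h}=-x_h$. So $K$ is $\Z$ or $\Z/2$, and its only automorphisms are $\pm1$. Thus the isomorphism $\Gamma'\cong\Gamma$ carries $[q']$ to $[q]^{\pm1}$. If the sign is negative, compose with the automorphism $\iota$ of $\Gamma$, which inverts $q$.
\end{proof}

\section{Orbits of winding functions under the mapping class group}

\noindent To make Theorem \ref{ThmGeometric} explicit we classify a line field and a cohomology class simultaneously. We use the generalized winding numbers of Humphries and Johnson \cite{HJ}.

\subsection{Winding functions and their invariants}
Let $S$ be a closed connected oriented surface of genus $g$, let $\cP\subset S$ be finite and non-empty, and let $N$ be an abelian group. A \textbf{winding function} is a homomorphism $\theta$ to $N$ from the first homology of the unit tangent bundle of $S\setminus\cP$. We evaluate it on immersed loops through their tangent lifts. Let $\epsilon$ be its value on a small contractible counter-clockwise circle. For $p\in\cP$ let $\partial_p$ be a small counter-clockwise circle around $p$, and put $b_p=\theta(\partial_p)-\epsilon$. Let $B\subseteq N$ be the subgroup generated by all $b_p$.

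\begin{definition}\label{DefArf}
If $g\leq1$, put $\ov N=N/B$ and $\bar\epsilon=0$. If $g\geq2$, put $\ov N=N/(B+2\Z\epsilon)$ and let $\bar\epsilon$ be the class of $\epsilon$. Choose simple loops $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ in $S\setminus\cP$ which form a geometric symplectic basis of $S$. Put $x_i=\theta(\alpha_i)+\bar\epsilon$ and $y_i=\theta(\beta_i)+\bar\epsilon$ in $\ov N$, and define
\[U=\langle\bar\epsilon,x_1,y_1,\dots,x_g,y_g\rangle\subseteq\ov N,\qquad
\Arf=\sum_{i=1}^gx_i\otimes y_i\ \in\ W=\frac{U\otimes U}{\langle u\otimes(u+\bar\epsilon)\mid u\in U\rangle}.\]
\end{definition}

\noindent For $\bar\epsilon=0$ we have $W=\bigwedge^2U$. For $U=\{0,\bar\epsilon\}\cong\Z/2$ we recover the classical Arf invariant.

\begin{thm}\label{ThmOrbits}
The group $U$ and the element $\Arf$ do not depend on the basis. Two winding functions differ by an orientation-preserving diffeomorphism fixing $\cP$ pointwise if and only if they have the same $\epsilon$, the same $b_p$ for all $p$, and the same $U$ and $\Arf$.
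\end{thm}

\subsection{Two lemmas on symplectic lattices}
Let $M$ be a lattice with a unimodular alternating form and a symplectic basis $\alpha_i,\beta_i$. The group $\Symp(M)$ is generated by the transvections $\tau_v(x)=x+\langle v,x\rangle v$. It acts transitively on primitive vectors and on pairs $(v,w)$ with $\langle v,w\rangle=1$. For finite $U$ the first lemma is due to Edmonds \cite{Ed}.

\begin{lem}\label{LemLinear}
Let $\xi,\xi'\colon M\to U$ be surjective homomorphisms with $\sum_i\xi(\alpha_i)\wedge\xi(\beta_i)=\sum_i\xi'(\alpha_i)\wedge\xi'(\beta_i)$ in $\bigwedge^2U$. Then they lie in the same $\Symp(M)$-orbit.
\end{lem}
\begin{proof}
Write $U=\bigoplus_{i=1}^s\Z/n_i$ with $n_i\geq0$ and $n_{i+1}\mid n_i$. Write the components of $\xi$ and $\xi'$ as $\langle v_i,-\rangle$ and $\langle v_i',-\rangle$. The hypothesis says that $\langle v_i,v_j\rangle\equiv\langle v_i',v_j'\rangle$ modulo $n_j$ for $i<j$. We use induction on $s$.

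Suppose that $n_s>0$. By induction we may assume $v_i=v_i'$ for $i<s$. Let $K\subseteq M$ be the orthogonal complement of these vectors. Let $p$ be a prime divisor of $n_s$, and let $p^e$ be its exact power in $n_s$. By surjectivity, $v_1,\dots,v_s$ are linearly independent modulo $p$, and so are $v_1',\dots,v_s'$. Hence $K$ maps onto the orthogonal complement of $v_1,\dots,v_{s-1}$ in $M/p^eM$. Moreover, neither $\langle v_s,-\rangle$ nor $\langle v_s',-\rangle$ vanishes on $K$ modulo $p$.

Choose $w\in K$ with $w\equiv v_s'-v_s$ modulo $p^e$. If $\langle v_s,v_s'\rangle$ is prime to $p$, a power of $\tau_w$ sends $v_s$ to $v_s'$ modulo $p^e$. Otherwise choose $x\in K$ such that $\langle v_s,x\rangle$ and $\langle v_s',x\rangle$ are both prime to $p$. This is possible since a vector space is not a union of two proper subspaces. Then go from $v_s$ to $v_s+x$, and on to $v_s'$, as before. All exponents can be taken divisible by $n_s/p^e$, so we can treat the primes one at a time.

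Suppose that $n_s=0$, so that $U=\Z^s$. The case $s=1$ is transitivity on primitive vectors. For $s\geq2$, change the basis of $U$ so that $\langle v_1,v_j\rangle=0$ for $j<s$, and put $\delta=\langle v_1,v_s\rangle$. By surjectivity there is $w$ with $\langle v_1,w\rangle=1$ and $\langle v_j,w\rangle=0$ for $j>1$, and there is a similar $w'$ for $\xi'$. We may assume $(v_1,w)=(v_1',w')$.

The orthogonal complement $M_0$ of this pair contains $v_2,\dots,v_{s-1}$ and $y=v_s-\delta w$. Pairing with these vectors maps $M_0$ onto $\Z^{s-2}\oplus\Z/\delta$, and hence onto $\Z^{s-2}\oplus\Z/\delta^2$. The same holds for $\xi'$. By induction we may assume $v_j=v_j'$ for $j<s$ and $v_s'=v_s+\delta^2x$ with $x\in M_0$. If $\delta=0$ we are done. Otherwise $x$ is orthogonal to $v_2,\dots,v_{s-1}$, and the symplectic map
\[v_1\mapsto v_1,\qquad w\mapsto w+\delta x-\langle x,y\rangle v_1,\qquad u\mapsto u+\delta\langle x,u\rangle v_1\quad(u\in M_0)\]
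fixes $v_1,\dots,v_{s-1}$ and sends $v_s$ to $v_s'$.
\end{proof}

\begin{lem}\label{LemQuadratic}
Let $\bar\epsilon\in U$ satisfy $2\bar\epsilon=0$. Consider maps $\xi\colon M\to U$ whose values generate $U$ and which satisfy
\begin{equation}\label{EqQuadratic}\xi(x+y)=\xi(x)+\xi(y)+\langle x,y\rangle\bar\epsilon.\end{equation}
Two of them lie in the same $\Symp(M)$-orbit if and only if they have the same invariant $\Arf\xi=\sum_i\xi(\alpha_i)\otimes\xi(\beta_i)\in W$.
\end{lem}
\begin{proof}
In $W$ we have $u\otimes u'=-u'\otimes u$ and $u\otimes u=\bar\epsilon\otimes u$. For $v=\sum_i(s_i\alpha_i+t_i\beta_i)$ we have $\xi(v)=\sum_i(s_i\xi(\alpha_i)+t_i\xi(\beta_i)+s_it_i\bar\epsilon)$. Expanding gives
\begin{equation}\label{EqArf}
\Arf\big(\xi+\langle v,-\rangle u\big)=\Arf\xi+\xi(v)\otimes u,\qquad
\xi\circ\tau_v^n=\xi+n\langle v,-\rangle\big(\xi(v)+\bar\epsilon\big).
\end{equation}
So $\Arf$ is invariant under transvections, and hence under $\Symp(M)$.

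Conversely, let $\Arf\xi=\Arf\xi'$. Put $\xi_v=\xi+\langle v,-\rangle\bar\epsilon$, which depends only on $v$ modulo $2M$. By Lemma \ref{LemLinear} for $U/\langle\bar\epsilon\rangle$, we may assume that $\bar\epsilon\neq0$ and $\xi'=\xi_v$ for some $v$. Then $\xi(v)\otimes\bar\epsilon=0$ in $W$ by \eqref{EqArf}.

Decompose $U$ into cyclic groups of prime power or infinite order, in such a way that $\bar\epsilon=2^at$ for the generator $t$ of one summand. Write $x_t,x_s,\dots$ for the coordinates of $x\in U$. Let $s\neq t$ be a generator whose order is infinite or divisible by $2^{a+1}$. The bilinear form
\[(x,y)\mapsto\frac{x_sy_t-x_ty_s}{2^{a+1}}+\frac{x_sy_s}2\ \in\mathbb Q/\Z\]
factors through $W$ and sends $(x,\bar\epsilon)$ to $x_s/2$. So $\xi(v)_s$ is even. If $a=0$, the form $x_ty_t/2$ shows that $\xi(v)_t$ is even too, and hence $\xi(v)\in2U$. If $a\geq1$, we conclude that modulo $2U$ the element $\xi(v)$ is a sum of elements $u$ with $2^au=\bar\epsilon$. In this case $\bar\epsilon\in2U$, and $\xi$ is linear and surjective modulo $\bar\epsilon$.

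In both cases we can therefore write $v=v_0+v_1+\dots+v_n$ with $\xi(v_0)\in2U$ and $2^a\xi(v_i)=\bar\epsilon$ for $i\geq1$, where $n=0$ if $a=0$. We have $\xi(v_0+2x)=\xi(v_0)+2\xi(x)$, and $2\xi$ maps onto $2U$. After changing $v_0$ modulo $2M$ we may thus assume $\xi(v_0)=0$. Now \eqref{EqArf} gives $\xi\circ\tau_{v_0}=\xi_{v_0}$, and $\xi_w\circ\tau_{v_i}^{2^a}=\xi_{w+v_i}$ for all $w$ and all $i\geq1$. So $\xi_v$ lies in the orbit of $\xi$.
\end{proof}

\subsection{Completeness of the invariants}
\begin{proof}[Proof of Theorem \ref{ThmOrbits}]
Put $M=H_1(S)$ and consider the winding functions with given $\epsilon$ and $b_p$. Any two of them differ by a homomorphism $M\to N$. This settles the case $g=0$.

A Dehn twist $\tau_\alpha$ changes $\theta$ by $\pm\langle\alpha,-\rangle\theta(\alpha)$, with a universal sign \cite{HJ}. Let $\alpha$ be one of the basis loops, and let $\alpha'$ be a disjoint homologous simple loop. Then $\tau_{\alpha'}\tau_\alpha^{-1}$ changes $\theta$ by $\pm\langle\alpha,-\rangle(\theta(\alpha')-\theta(\alpha))$. We can choose $\alpha'$ so that the two loops bound an annulus which meets $\cP$ exactly in a given point $p$. If $g\geq2$, we can also choose it so that they bound a surface of genus one which avoids $\cP$. By the Poincar\'e--Hopf theorem, $\theta(\alpha')-\theta(\alpha)$ is $\pm b_p$ in the first case and $\pm2\epsilon$ in the second. Hence two winding functions which agree in $\ov N$ lie in the same orbit.

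Modulo $B$, the function $\theta$ factors through the homology of the unit tangent bundle of $S$. We claim that there is a map $\xi\colon M\to\ov N$ which satisfies \eqref{EqQuadratic} and has $\xi([\gamma])=\theta(\gamma)+\bar\epsilon$ for all non-separating simple loops $\gamma$. For $g=1$, the bundle is $S\times S^1$ and such loops are isotopic to straight lines, so $\xi$ is the restriction of $\theta$ to $H_1(S)$. For $g\geq2$, we use Johnson's lift \cite{Jo}. It sends the class of $n$ disjoint simple loops to the sum of their tangent lifts plus $n$ fibres. Modulo twice the fibre, this lift is well defined, and it is additive up to $\langle x,y\rangle$ fibres. This proves the claim.

The map $\xi$ determines $\theta$ in $\ov N$, and its values generate $U$. The diffeomorphisms fixing $\cP$ act on $\xi$ through $\Symp(M)$, and they realize every element of this group. The theorem now follows from Lemma \ref{LemQuadratic}.
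\end{proof}

\section{Numerical invariants and derived equivalence classification}

\noindent We combine the last two sections to prove Theorem \ref{IntroA}, and then specialize to fractional and ordinary Brauer graph algebras. The field $k$ is algebraically closed in Sections \ref{SecNumerical} and \ref{SecFractional}.

\subsection{A complete set of invariants}\label{SecNumerical}
Let $S=\Sigma/\langle\nu\rangle$ and let $g$ be its genus. Let $\cP=V\sqcup O\sqcup\ov F\subset S$, where $\ov F$ is the image of $F$, and $O$ is the image of the midpoints of the edges reversed by a power of $\nu$. Over $S\setminus\cP$ the map $\Sigma\to S$ is a cyclic cover, and $\eta$ descends to $S\setminus\cP$. For an immersed loop $\gamma$ in $S\setminus\cP$ define:
\begin{itemize}
\item $\omega(\gamma)\in\Z$, its winding number;
\item $\phi(\gamma)\in\Z/r$, such that a lift of $\gamma$ starting at $x$ ends at $\nu^{\phi(\gamma)}x$;
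\item $\kappa(\gamma)\in k^*$, the value of $q$ on the full preimage of $\gamma$.
\end{itemize}
Then $\theta=(\omega,\phi,\kappa)$ is a winding function with values in $N=\Z\times\Z/r\times k^*$. For $v\in V$ and $o\in O$ we have
\begin{equation}\label{EqLocal}
\epsilon=(2,0,1),\qquad\theta(\partial_v)=(0,m_v^{-1},1),\qquad\theta(\partial_o)=(1,r/2,1).
\end{equation}
For $p\in\ov F$, the number $\omega(\partial_p)$ is the perimeter of the face $p$ of $\Gamma/\langle\nu\rangle$. Let $U$ and $\Arf$ be the invariants of $\theta$.

\begin{lem}\label{LemKappa}
For fixed $(\Gamma,d)$, the class $[q]$ and the function $\kappa$ determine each other.
\end{lem}
\begin{proof}
As $k^*$ is divisible, $[q]$ carries the same information as the restriction of $q$ to $\ker\var$. Write a $1$-chain of $\Gamma$ as a function $x\colon H\to\Z$ with $x(\iota h)=-x(h)$. By \eqref{EqVar}, the coefficient of $a_h$ in $\var(x)$ is $\sum_{0\leq i<d(h)}x(\rho^{-i}h)$. Consecutive coefficients at a vertex $v$ differ by $x(h)-x(\nu^{-1}h)$, and the coefficients at $v$ add up to $d(v)\sum_{h\in v}x(h)$. So $\ker\var$ consists of the $\nu$-invariant cycles of $\Gamma$. These vanish on reversed edges. Since $\nu$ fixes all vertices, they are exactly the full preimages of the cycles of $\Gamma/\langle\nu\rangle$.
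\end{proof}

\begin{thm}\label{ThmNumerical}
Let $\bG$ and $\bG'$ be biserial graphs, with $\bG$ not exceptional. Then $A(\bG)$ and $A(\bG')$ are derived equivalent if and only if the following data agree:
\begin{enumerate}
\item $r$, $g$ and $|O|$;
\item the multi-sets $\{m_v\}_{v\in V}$ and $\{\theta(\partial_p)\}_{p\in\ov F}$;
\item $U$ and $\Arf$.
\end{enumerate}
\end{thm}
\noindent By \eqref{EqLocal}, the data in (1) and (2) determine $\ov N$, so the comparison in (3) makes sense.
\begin{proof}
An isomorphism of decorated surfaces forces $r=r'$. It descends to an orientation-preserving map $S\to S'$ which respects $V$, $O$, $\ov F$, $m$ and $\theta$.

Conversely, let $r=r'$ and take a diffeomorphism $S\to S'$ with these properties. We may assume that it is conformal near $\cP$. It preserves $\phi$, so it lifts to an equivariant diffeomorphism $\Sigma\to\Sigma'$. The lift preserves winding numbers, since they can be computed in the quotient. It preserves $[q]$ by Lemma \ref{LemKappa}. So it is an isomorphism of decorated surfaces.

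By Theorem \ref{ThmOrbits} and \eqref{EqLocal}, such a diffeomorphism $S\to S'$ exists exactly when the data (1)--(3) agree. Now apply Theorem \ref{ThmGeometric}.
\end{proof}

\subsection{Fractional Brauer graph algebras}\label{SecFractional}
Let $q\equiv-1$. The full preimage of a closed walk along $l$ edges of $\Gamma/\langle\nu\rangle$ which avoids $O$ has $rl$ edges. If $r$ is odd, then $O=\emptyset$ and $l\equiv\omega$ modulo $2$ by \eqref{EqWinding}. So for every $r$ we have $\kappa=(-1)^{r\omega}$.

\begin{cor}\label{CorClosure}
A basic algebra which is derived equivalent to a biserial fractional Brauer graph algebra is a biserial fractional Brauer graph algebra.
\end{cor}
\begin{proof}
By Theorems \ref{ThmAllTilting} and \ref{ThmSpineToTilting}, it is $A(\bG')$ for some $\bG'$ with the same decorated surface. Thus $\kappa'=(-1)^{r\omega'}$. By Lemma \ref{LemKappa}, a rescaling of arrows gives $q'\equiv-1$.
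\end{proof}

\noindent Choose a vertex $v$ and put
\[\vartheta=\omega+2m_v\phi\in\Z/2r,\qquad n=\gcd\big(2r,\ \vartheta(\partial_p)-2\mid p\in\cP\big).\]
For any other vertex $w$, \eqref{EqLocal} shows that $n$ divides $2(m_v-m_w)$. So neither $n$ nor the reduction of $\vartheta$ modulo $n$ depends on $v$.

\begin{cor}\label{CorFractional}
Two biserial fractional Brauer graph algebras, not both exceptional, are derived equivalent if and only if they have the same data (1) and (2) of Theorem \ref{ThmNumerical}, both or neither of their graphs are bipartite, and the following invariant agrees:
\begin{enumerate}
\item[(a)] if $g=1$, the number $\gcd\big(n,\vartheta(\alpha_1),\vartheta(\beta_1)\big)$;
\item[(b)] if $g\geq2$, the graphs are bipartite and $4\mid n$, the residue
\[\sum_{i=1}^g\Big(\frac{\vartheta(\alpha_i)}2+1\Big)\Big(\frac{\vartheta(\beta_i)}2+1\Big)\in\Z/2.\]
\end{enumerate}
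In all other cases there is no further condition.
\end{cor}
\begin{proof}
Since $\kappa$ is a function of $\omega$, we may take $N=\Z\times\Z/r$. The map $N\to\Z/2r$ which defines $\vartheta$ is surjective, and its kernel is generated by $b_v=(-2,m_v^{-1})$. So $N/B=\Z/n$. The graph $\Gamma$ is bipartite if and only if $\omega$ is even on all loops. This holds if and only if $n$ and all $\vartheta(\alpha_i)$ and $\vartheta(\beta_i)$ are even. So bipartiteness is determined by the data of Theorem \ref{ThmNumerical}.

If $g=1$, then $U\subseteq\Z/n$ is described by (a), and $W=\bigwedge^2U=0$. Let $g\geq2$, so that $\ov N=\Z/\gcd(n,4)$ and $\bar\epsilon=2$. If $\Gamma$ is not bipartite, then $U=\ov N$, and the relation $1\otimes3=0$ gives $W=0$. If $\Gamma$ is bipartite, then $U=\langle\bar\epsilon\rangle$. This group is non-zero exactly when $4\mid n$, and then $\Arf$ is the residue in (b).
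\end{proof}

\noindent If $r=1$, then $n\mid2$, and we recover the theorem of Opper and Zvonareva. If $O\neq\emptyset$, then $n$ divides both $2r$ and the odd number $m_vr-1$. So $n=1$, and for non-admissible algebras the data (1) and (2) are already complete.

\subsection{Brauer graph algebras over an arbitrary field}
Let $k$ be any field. Call a vertex $v$ of a Brauer graph \textbf{obstructed} if $-1$ is not an $m_v$-th power in $k$. If the graph is bipartite, let $M_+$ and $M_-$ be the multi-sets of multiplicities of the obstructed vertices in its two colour classes.

\begin{cor}\label{CorBGA}
Two non-local Brauer graph algebras over $k$ are derived equivalent if and only if they satisfy the Opper--Zvonareva conditions and, in the bipartite case, have the same unordered pair $\{M_+,M_-\}$.
\end{cor}
\begin{proof}
The Opper--Zvonareva conditions are necessary by extension of scalars, so assume them. By Theorem \ref{ThmOrbits} and the computation in Corollary \ref{CorFractional}, every bijection $V\to V'$ which preserves $m$ extends to an orientation-preserving diffeomorphism $f\colon(\Sigma,V,F)\to(\Sigma',V',F')$ which preserves the line fields. On loops $q=(-1)^\omega$. So for any such $f$, the class $f^*q'/q$ is the coboundary of a function $s\colon V\to\{\pm1\}$.

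Here $r=1$, so $\var$ sends a path from $v$ to $w$ to $m_v\partial_v-m_w\partial_w$. The loops $\partial_v$ are part of a basis of $H_1(\Sigma^\circ)$. Hence $f^*[q']=[q]$ if and only if there is $\lambda\in k^*$ such that $\lambda s(v)$ is an $m_v$-th power for every $v$.

We claim that this holds if and only if $s$ is constant on the obstructed vertices. If it is constant there, take $\lambda=\pm1$. Conversely, suppose that $\lambda$ exists and $s(v)\neq s(w)$. Then $-1$ is a $\gcd(m_v,m_w)$-th power. One of $m_v$ and $m_w$ is an odd multiple of this divisor, so $v$ and $w$ are not both obstructed. This proves the claim.

If no vertex is obstructed, the algebras are therefore derived equivalent by Theorem \ref{ThmGeometric}. This covers the only exceptional non-local Brauer graph, the bigon with multiplicities one. In all other cases Theorem \ref{ThmGeometric} applies in both directions.

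If the graphs are bipartite, then $q$ and $q'$ are the coboundaries of the colourings, and $s$ is their ratio. So $f$ is an isomorphism exactly when it preserves the colours of all obstructed vertices or reverses them all. Such an $f$ exists if and only if the pairs $\{M_+,M_-\}$ agree.

If the graphs are not bipartite, there is a simple loop $\alpha$ with $\omega(\alpha)$ odd. Given $v\in V$, choose a parallel loop $\alpha'$ such that the annulus between them meets $V\cup F$ exactly in $v$. Then $\omega(\alpha')=\omega(\alpha)\pm2$ is odd. The diffeomorphism $\tau_\alpha^{\omega(\alpha')}\tau_{\alpha'}^{-\omega(\alpha)}$ preserves the winding numbers of all loops. It multiplies the value of $q$ on an arc $\gamma$ by $(-1)^{\langle\alpha,\gamma\rangle+\langle\alpha',\gamma\rangle}$, which is $-1$ if and only if exactly one end of $\gamma$ is at $v$. Composing $f$ with it changes $s$ at $v$ alone. So $s$ can be made constant.
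\end{proof}

\subsection{Concluding remarks}
The following examples show that each of the new invariants is needed.

\begin{exa}\label{ExCounter}
Let $k$ be algebraically closed. Take $H=\Z/12$, $\rho(h)=h+1$, $d=4$ and $q\equiv-1$, with either of the involutions
\[\iota_1(h)=h+6,\qquad\iota_2=(0\ 2)(1\ 3)(4\ 6)(5\ 7)(8\ 10)(9\ 11).\]
We obtain two admissible algebras with six simple modules, $r=3$ and $m=1$. Both graphs are non-bipartite. In both cases the quotient graph consists of two loops on a torus. Its one face has $\omega=4$ and $\phi=-1$, so $n=6$. Thus all four conditions of \cite[Conjecture 1.4]{X3} hold.

For $h=0,1$, follow the edge from $h$ to $\iota h$ and then turn counter-clockwise by two steps. This gives two simple loops in $S$ which form a basis, each with $\omega=-1$. For $\iota_1$ both have $\phi=2$ and $\vartheta=3$. For $\iota_2$ both have $\phi=1$ and $\vartheta=1$. By Corollary \ref{CorFractional}(a), the algebras are not derived equivalent.

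For $g\geq2$, take a graph on a surface of genus $g$ with two vertices, $2g+1$ edges between them and one face. Every class $\phi$ modulo $2$ with value $1$ around both vertices defines a double cover. With $d=2g+1$, this gives an admissible algebra with bipartite graph, $r=2$ and $m\equiv1$. The face has $\omega=4g+2$ and $\phi=0$, so $n=4$. The values $\phi(\alpha_i)$ and $\phi(\beta_i)$ are arbitrary, so both residues occur in Corollary \ref{CorFractional}(b). Hence the conjecture fails in every positive genus.
\end{exa}

\begin{exa}
Let $k=\mathbb C$ and $r=1$, and let $\Gamma$ consist of two loops on a torus with multiplicatively independent scalars. Then $U\cong\Z^2$, and $\Arf$ generates $\bigwedge^2U\cong\Z$. Passing to the opposite algebra reverses the orientation and changes the sign of $\Arf$. So this weakly symmetric algebra is not derived equivalent to its opposite.
\end{exa}

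\begin{exa}
Consider a path with three vertices, with multiplicities $(2,2,1)$ or $(2,1,2)$. By Corollary \ref{CorBGA}, the two Brauer graph algebras are derived equivalent if and only if $-1$ is a square in $k$.
\end{exa}

\begin{rem}
Over a field which is not algebraically closed, we have made Theorem \ref{IntroC} numerical only for Brauer graph algebras. Brauer graph algebras have also been classified up to stable equivalence of Morita type \cite{LCLX}. Our method depends on tilting complexes, and it does not decide whether $U$ and $\Arf$ are invariant under such equivalences.
\end{rem}

\end{document}
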